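\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\V{\mathcal{V}}
\def\MV{\mathrm{MV}}
\def\Var{\mathrm{Var}}
\newcommand{\claim}[2]{\medskip\noindent{\bf Claim #1:} {\em #2}\par\smallskip}

\title{\bf The colorful Carath\'eodory problem and tropical polynomial systems can be solved in expected polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
We give a randomized algorithm that solves every rational instance of the colorful Carath\'eodory problem, in any dimension, in expected polynomial time. The same bound follows for Tverberg partitions, centerpoints and square tropical polynomial systems. We also approximate mixed volumes of polytopes to any relative error. The proof shows that the solution variety of these problems has a spectral gap, and that after a rescaling a random solution is well conditioned.}
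\end{quote}

\section{Introduction}
Consider the tropical form of polynomial system solving. Given finite sets $A_1,\ldots,A_n\subset\Z^n$ and coefficients $c_{i,a}$, find $w\in\R^n$ such that for every $i$
\begin{equation}\label{eq:trop}
 \max_{a\in A_i}\big(c_{i,a}+\langle a,w\rangle\big)\quad\text{is attained at least twice.}
\end{equation}
Up to sign, the valuations of the roots of a polynomial system over a valued field satisfy such equations. For generic coefficients the solutions correspond to the mixed cells, and finding them is the first stage of the polyhedral homotopy method \cite{HS}. Counted with multiplicities, their number is the mixed volume $\MV(A_1,\ldots,A_n)$ of the convex hulls, normalized as in Bernstein's theorem \cite{Bernstein}.

A close relative of \eqref{eq:trop} is the {\em colorful Carath\'eodory problem}. We are given finite sets $C_0,\ldots,C_n\subset\Q^n$, each with the origin in its convex hull. We must choose one point from each set so that the origin is in the convex hull of the chosen points. B\'ar\'any \cite{Barany} proved that this is always possible. Whether it can be done in polynomial time was asked by B\'ar\'any and Onn \cite{BO} in 1997.

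Our starting point is a theorem of Armentano and Beltr\'an \cite{AB}. For the polynomial eigenvalue problem, and for a general class of problems whose outputs lie on a curve, they show that the expected squared condition number is a quotient of degrees. Their proof integrates over the variety of input--output pairs. Since the work of Shub and Smale \cite{SS}, a main purpose of such averages has been to obtain algorithms. One draws a random input together with a random solution, and follows that solution to the given input \cite{BP}. This is how Smale's 17th problem was settled for random dense systems \cite{BP,Lairez}.

Two obstacles appear when the equations have different structures. There is no symmetry with which to draw the random solution, and the relevant quotient of degrees can be exponentially large. For sparse systems that quotient is the ratio of mixed area to mixed volume, see \cite{Mal2}. We remove both obstacles in the piecewise linear setting. The resulting bounds hold for every input. Throughout, time means bit operations and numbers are written in binary.

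\begin{theorem}\label{th:ccp}
There is a randomized algorithm that solves every instance of the colorful Carath\'eodory problem. Its answer is always correct, and its expected running time is polynomial in the size of the input.
\end{theorem}

\begin{corollary}\label{cor:tverberg}
The following can be computed in expected polynomial time, with $d$ and $r$ part of the input.
\begin{enumerate}
\item Given $(r-1)(d+1)+1$ points of $\Q^d$, a partition into $r$ parts and a point common to their convex hulls (a Tverberg partition).
\item Given $m$ points of $\Q^d$, a point such that every closed halfspace containing it contains at least $m/(d+1)$ of them (a centerpoint).
\end{enumerate}
\end{corollary}

\begin{theorem}\label{th:trop}
Let $A_1,\ldots,A_n\subset\Z^n$ be finite sets with $\MV(A_1,\ldots,A_n)>0$.
\begin{enumerate}
\item For any rational coefficients, an exact solution of \eqref{eq:trop} can be found in expected polynomial time.
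\item With probability at least $3/4$, the mixed volume can be approximated within a factor $1\pm\xi$ in time polynomial in the input size and $1/\xi$.
\end{enumerate}
\end{theorem}

All three statements are derived in Section~\ref{sec:ex} from one general result, Theorem~\ref{th:general}.

\begin{remark}
The closest earlier results that we know are the following. The algorithm of \cite{BO} is polynomial in $1/\rho$, where $\rho$ is the radius of a ball about the origin that lies in the hull of every normalized set. This radius may be zero or exponentially small. The general problem was placed in $\mathrm{PPAD}\cap\mathrm{PLS}$ in \cite{MMSS}, and a relaxation that allows $\lceil\varepsilon n\rceil$ points from each set was solved in \cite{MS}. Points of depth $\Omega(m/d)$ are computed in \cite{Cher}. The methods of \cite{Mal1,Jensen} list all mixed cells, and there may be exponentially many. The approximation of mixed volumes was studied in \cite{DGH}, and Gurvits \cite{Gurvits} achieved a factor $e^n$.
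\end{remark}

\begin{remark}
Several ingredients come from elsewhere. The reading of the Alexandrov--Fenchel inequality as a spectral gap goes back to Hilbert, see \cite{SvH}. Log-concavity was used to prove rapid mixing for matroids in \cite{ALOV}. Allowing defects and learning their weights is an idea of Jerrum, Sinclair and Vigoda \cite{JSV}, and rescaling by convex minimization is central in \cite{Gurvits}. Pivoting along a random line has been analyzed since \cite{Smale}. The constancy of the degree in Claim~1 is a case of the tropical push-forward formula \cite{ST}. The new step is to apply the Alexandrov--Fenchel inequality to the solution variety itself, in a metric in which its cells are well separated.
\end{remark}

\begin{remark}
The exponents of our polynomial bounds are large, and we have not tried to reduce them. We obtain neither a deterministic nor a strongly polynomial algorithm.
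\end{remark}

\section{Geometric framework: a general result}
A {\em color} is a list of at least two vectors of $\R^n$ whose sum is zero. Repetitions are allowed. A {\em system} is an $n$-tuple of colors $V=(V_1,\ldots,V_n)$. We write $V_j=(v_{j,1},\ldots,v_{j,m_j})$ and $N=\sum_jm_j$. A {\em choice} $\sigma$ picks an index $\sigma_j$ in each color, and $V_\sigma$ is the matrix with columns $v_{j,\sigma_j}$. We study the problem:
\begin{center}
Given $c\in\R^n$, find $\sigma$ such that $\det V_\sigma\ne0$ and $V_\sigma^{-1}c\ge0$.
\end{center}
Such a $\sigma$ is a {\em solution} for the input $c$. The input is {\em generic} if it lies in no proper subspace spanned by vectors of $V$. For generic $c$ we define the {\em degree}
\[
 \Delta(V)=\sum_{\sigma\text{ a solution for }c}|\det V_\sigma| .
\]

\begin{theorem}\label{th:general}
The degree does not depend on the generic input. Assume that $V$ is rational and that $\det V_\sigma\neq0$ for some $\sigma$. Then:
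\begin{enumerate}
\item For every $c\in\Q^n$, a solution can be found in expected polynomial time.
\item With probability at least $3/4$, the degree can be approximated within a factor $1\pm\xi$ in time polynomial in the size of $V$ and $1/\xi$.
\end{enumerate}
\end{theorem}

We use the following notation.
\begin{itemize}
\item $|\cdot|$ is the standard Euclidean norm, and $e_1,\ldots,e_n$ is the standard basis.
\item $V$ is {\em bounded} if all coordinates of all its vectors lie in $[-2,2]$.
\item $V$ is {\em $\kappa$-round}, with $\kappa\ge1$, if it is bounded and, for all $j$ and $k$, the color $V_j$ contains a vector $te_k$ with $t\ge1/\kappa$.
\item $\mathsf V$ and $S$ denote mixed volumes and mixed area measures \cite[Sec.~5.1]{Schneider}, and $K[k]$ stands for $k$ copies of the body $K$.
\end{itemize}
Our main tool is the Alexandrov--Fenchel inequality \cite[Sec.~7.3]{Schneider}. For convex bodies $K,K'$ in $\R^m$ and any list $\mathcal C$ of $m-2$ further convex bodies,
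\begin{equation}\label{eq:AF}
 \mathsf V(K,K',\mathcal C)^2\ge \mathsf V(K,K,\mathcal C)\,\mathsf V(K',K',\mathcal C).
\end{equation}

\subsection{Proof of Theorem \ref{th:general}}
The proof is a sequence of eight claims. Claims 3 and 4 draw a random point of the solution variety. Claims 5 and 6 turn it into a random solution of a round system. Claim 7 reduces every system to a round one. The algorithmic statements are trivial for $n=1$, so from Claim 2 on we take $n\ge2$.

\claim{1}{The degree is independent of the generic input. It is symmetric in the colors and additive under concatenation in each color. It is multiplied by $t$ when one color is multiplied by $t>0$. If $v$ is a vector of $V_j$, then replacing $V_j$ by $(v,-v)$ does not increase the degree.}

A {\em wall} $W$ of color $j$ is a choice of linearly independent vectors from the other $n-1$ colors. Let $V_W$ be the $n\times(n-1)$ matrix that they form, and put $\ell_W(v)=\det(V_W,v)$. The norm of this linear form satisfies $|\ell_W|^2=\det(V_W^TV_W)$.

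Move the input along a segment that has generic endpoints and avoids every subspace of dimension at most $n-2$ spanned by vectors of $V$. A choice starts or ceases to be a solution only when the input crosses the relative interior of exactly one facet of its cone. Suppose that the input crosses the cone $V_W\R_+^{n-1}$. The solutions that disappear through $W$ complete it with a vector of $V_j$ on one side of $\ker\ell_W$. Those that appear complete it with a vector on the other side. Since $\sum_a\ell_W(v_{j,a})=0$, both groups have total weight
\[
 \phi(W)=\tfrac12\sum_a|\ell_W(v_{j,a})|.
\]
Any two generic points are joined by two such segments, so the degree is constant. Symmetry, additivity and homogeneity are now clear from the definition.

For the last assertion, take a solution for a generic $c$ after the replacement. It consists of a wall $W$ and one of $\pm v$, and the sign is determined by $W$. For large $T$, the wall $W$ together with $v$ is a solution of $V$ for the generic input $c+Tv$, and it has the same weight. This proves the claim.

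\smallskip
We record two consequences. First, by a change of variables, every measurable $q\ge0$ satisfies
\begin{equation}\label{eq:area}
 \sum_\sigma\det(V_\sigma)^2\int_{\R_+^n}q(V_\sigma s)\,ds=\Delta(V)\int_{\R^n}q .
\end{equation}
Second, call a random solution {\em fair} if it equals each solution $\sigma$ with probability $|\det V_\sigma|/\Delta(V)$. We follow a solution along a segment as above by {\em random pivoting}. When it disappears through a wall $W$ of color $j$, we replace its $j$th vector by a vector $v_{j,a}$ on the other side, chosen with probability $|\ell_W(v_{j,a})|/\phi(W)$. A fair solution then remains fair. If the segment meets the cone of $W$, a fair solution pivots at $W$ with probability $\phi(W)/\Delta(V)$.

\claim{2}{Fix $n-2$ colors, and let $[X,Y]$ be the degree of the system obtained by adding the colors $X$ and $Y$. For any four colors,}
\[
 [X,X']\,[Y,Y']\le\big([X,Y]+[X',Y]\big)\big([X,Y']+[X',Y']\big).
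\]

Let $Q$ be the $n\times N'$ matrix whose columns are the vectors of all $n+2$ colors, and let $m_l$ be the sizes of these colors. We may assume that $Q$ has rank $n$, as otherwise all the degrees vanish. Let $\mathcal R\subset\R^{N'}$ be the row space of $Q$. Let $K_l$ be the image in $\R^{N'}/\mathcal R$ of the standard simplex on the coordinates of color $l$. The sum of the coordinates of a color vanishes on $\mathcal R$. Hence, for $t_l>0$, the body $\sum t_lK_l$ has dimension $D=\sum(m_l-1)-n$.

Fix a generic $c$. The polyhedron $\{s\ge0:Qs=c\}$ is nonempty, because the columns of $Q$ positively span $\R^n$, and its vertices are nondegenerate. Minimize $\langle z,s\rangle$ over it, for $z\ge0$. By linear programming duality, $z$ is congruent modulo $\mathcal R$ to a nonnegative vector that vanishes on an optimal basis $B$. If that vector is positive outside $B$, then $B$ is the only optimal basis.

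Thus $\sum t_lK_l$ is tiled by images of products of simplices, one for each feasible basis $B$. The $l$th simplex has dimension $k_l=m_l-1-b_l$, where $b_l$ is the number of columns of color $l$ in $B$. The Jacobian of the quotient map on $\{z:z_B=0\}$ is proportional to $|\det Q_B|$. Therefore
\[
 \mathrm{vol}_D\Big(\sum_l t_lK_l\Big)=\mathrm{const}\cdot\sum_B|\det Q_B|\prod_l\frac{t_l^{k_l}}{k_l!}.
\]
Let $\mathcal C$ consist of $m_l-2$ copies of each $K_l$, which makes $D-2$ bodies. Write $K\cdot K'=\mathsf V(K,K',\mathcal C)$. Comparing coefficients, we find that up to a common positive factor the product of any two of $K_X,K_{X'},K_Y,K_{Y'}$ is the bracket of the other two colors. For example, $K_X\cdot K_{X'}=[Y,Y']$.

Put $K=K_X+K_{X'}$ and apply \eqref{eq:AF} to $K$ and $K_Y+tK_{Y'}$:
\[
 (K\cdot K_Y+t\,K\cdot K_{Y'})^2\ge 4t\,(K_X\cdot K_{X'})(K_Y\cdot K_{Y'}).
\]
Dividing by $4t$ and taking the infimum over $t>0$ gives the claim.

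\medskip
We now introduce the solution variety. Let $\E=\prod_j\R^{m_j-1}$ and $m=\dim\E$. In the $j$th factor choose unit vectors $q_{j,1},\ldots,q_{j,m_j}$ that are the vertices of a regular simplex centered at $0$. We call the union of the rays $\R_+q_{j,a}$ the $j$th {\em star}. The solution variety is the product of the stars,
\[
 \V=\Big\{x=\sum_js_jq_{j,\sigma_j}:\ \sigma\text{ a choice},\ s\in\R_+^n\Big\}.
\]
Each color sums to zero, so there is a linear map $\Pi:\E\to\R^n$ with $\Pi q_{j,a}=v_{j,a}$. It sends the point $x=(\sigma,s)$ to the input $V_\sigma s$. For $0<\tau\le1$ put
\[
 \|x\|^2=|\Pi x|^2+\tau^2|x|^2,\qquad G_\sigma=V_\sigma^TV_\sigma+\tau^2I .
\]
On the cell $\sigma$ we have $\|x\|^2=s^TG_\sigma s$. Let $\mu$ be the probability measure on $\V$ that is proportional to $\det G_\sigma\,e^{-\|x\|}\,ds$.

\claim{3}{If $f:\E\to\R$ is bounded and $C^1$ with bounded gradient, then}
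\[
 \Var_\mu f\le n(n+5)\,\tau^{-2}\int|\nabla f|^2\,d\mu .
\]

Regard $\E$ as a Euclidean space with the norm $\|\cdot\|$. Let $\langle\cdot,\cdot\rangle_\tau$ be its inner product, $M$ the matrix of this product, and $\mathbb B$ the unit ball. For $t_1,\ldots,t_n>0$ the polytope
\[
 T(t)=\{y\in\E:\langle y,q_{j,a}\rangle_\tau\le t_j\text{ for all }j,a\}
\]
is the image under $M^{-1}$ of a product of regular simplices. Hence $T(t)=\sum t_jT_j$ for fixed simplices $T_j$.

For any polytope $T$, the measure $S(T[m-n],\mathbb B[n-1])$ is a constant times the sum, over the faces $F$ of dimension $m-n$, of $\mathrm{vol}(F)$ times the spherical measure on the normal cone of $F$ \cite[Sec.~4.2]{Schneider}. Apply this to $T(t)$ and take the coefficient of $\prod t_j^{m_j-2}$. On one side we obtain a multiple of
\[
 \nu=S(T_1[m_1-2],\ldots,T_n[m_n-2],\mathbb B[n-1]).
\]
On the other side, the faces that contribute are the products $F_\sigma$ of one facet of each simplex. The normal cone of $F_\sigma$ is the cell $\sigma$ of $\V$.

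Let $U$ be the span of the standard orthonormal vectors $q_{j,\sigma_j}$. The faces $MF_\sigma$ all have the same standard volume, and $MF_\sigma$ is parallel to the standard orthogonal complement $U^\perp$. Jacobi's identity on complementary minors gives
\[
 \det(M^{-1}|_{U^\perp})=\det(M|_U)/\det M=\det G_\sigma/\det M ,
\]
where the restrictions are those of quadratic forms. So $\mathrm{vol}(F_\sigma)$ is proportional to $\sqrt{\det G_\sigma}$. The volume element of the cell is $\sqrt{\det G_\sigma}\,ds$. It follows that $\mu$ is the law of $r\theta$, where $\theta$ has law proportional to $\nu$ and $r$ is an independent sum of $n$ standard exponential variables.

A standard exponential variable has Poincar\'e constant $4$ \cite{BL}. By tensorization, $\Var\,\psi(r)\le4n\,\mathrm E\,\psi'(r)^2$. Since $n\ge2$, Lemma~\ref{lem:poincare} applies to $\nu$, and we use it for the function $\theta\mapsto\mathrm E_rf(r\theta)$. Write $\|df\|$ for the dual norm of the differential. By the Cauchy--Schwarz inequality,
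\[
 \Var_\mu f=\mathrm E_\theta\Var_rf+\Var_\theta\mathrm E_rf\le(4n+\mathrm E\,r^2)\int\|df\|^2d\mu .
\]
Finally, $\mathrm E\,r^2=n(n+1)$ and $\|df\|\le|\nabla f|/\tau$.

\claim{4}{Let $V$ be rational and bounded, and let $0<\eta<1$. In time polynomial in the size of $V$, $1/\tau$ and $1/\eta$, one can draw a cube in a cell of $\V$ such that a uniform point of the cube has law within total variation $O(\eta)$ of $\mu$.}

We take $\tau$ and $\eta$ to be reciprocals of integers. Cut every ray of every star into segments of length $h=\eta/n^2$. A {\em cube} $z=(z_1,\ldots,z_n)$ is a product of such segments. Write $z\sim_jz'$ if $z$ and $z'$ differ only in the $j$th factor, and $z_j,z'_j$ share an endpoint. Each cube has at most $N$ neighbors.

We have $\|q_{j,a}\|^2\le5n$, so $\|x\|$ varies by $O(\eta)$ on a cube. Changing one index of $\sigma$ multiplies $\det G_\sigma$ by at most
\[
 \Lambda=5n/\tau^2 ,
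\]
because the squared $\|\cdot\|$-distance from $q_{j,\sigma_j}$ to the span of the other chosen vectors lies in $[\tau^2,5n]$.

Give each cube a rational weight that is within a factor $1+O(\eta)$ of $\det G_\sigma\,e^{-\|x\|}$ at its corner. Let $\omega$ be the resulting probability on cubes. A uniform point of an $\omega$-random cube has law within $O(\eta)$ of $\mu$. We run the Metropolis chain for $\omega$ that proposes each neighbor with probability $1/(2N)$. This chain is lazy and reversible, and neighboring weights differ by a factor $O(\Lambda)$. We now bound its spectral gap.

Put $\delta=h/(nN\Lambda)$. For each segment $z_j$ take a $C^1$ function on $\R^{m_j-1}$ with values in $[0,1]$ that equals $1$ on the segment, vanishes at distance $\delta$ or more from it, and has gradient $O(1/\delta)$. Divide these functions by their sum, modified away from the star so that it stays bounded below. We obtain functions $p_{z_j}$ that sum to $1$ near the star and have gradient $O(N/\delta)$ on it. The rays make obtuse angles. Hence $p_{z_j}=1$ at the points of $z_j$ that are farther than $\delta$ from its endpoints. The part of the star outside $z_j$ on which $p_{z_j}>0$ has length at most $N\delta$.

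Given a bounded function $F$ on cubes, define
\[
 f(x)=\sum_zF(z)\prod_jp_{z_j}(x_j).
\]
Then $f=F(z)$ on a fraction $(1-2\delta/h)^n\ge1/2$ of the cube $z$. Therefore $\Var_\omega F=O(\Var_\mu f)$.

Next let $x\in\V$, with $x_j$ in the segment $y_j$. The gradients of the functions $p_{z_j}$ at $x_j$ sum to zero, and only $y_j$ and its neighbors contribute. The inequalities of Jensen and Cauchy--Schwarz give
\[
 |\nabla_jf(x)|^2\le O(N^3/\delta^2)\sum_{z:\,z_j=y_j}\ \prod_{i\ne j}p_{z_i}(x_i)\sum_{z'\sim_jz}(F(z')-F(z))^2 .
\]
Fix $z$. A point $x$ that contributes to its term lies in a cube that touches $z$. If $x_i\notin z_i$ for exactly $k$ indices $i$, then the density of $\mu$ at $x$ is $O(\Lambda^k\omega(z)/h^n)$. Summing over the possible sets of indices,
\[
 \int_{x_j\in z_j}\prod_{i\ne j}p_{z_i}(x_i)\,d\mu\le O(\omega(z))\,(1+N\delta\Lambda/h)^n=O(\omega(z)).
\]
Together with Claim 3, this yields
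\[
 \Var_\omega F\le O\Big(\frac{n^2N^3}{\tau^2\delta^2}\Big)\sum_j\sum_{z\sim_jz'}\omega(z)(F(z')-F(z))^2 .
\]
So the spectral gap is inverse polynomial.

Start the chain at a cube $z_0$ that contains the origin. We have $\det G_\sigma\ge\tau^{2n}$, and the total mass of $\det G_\sigma\,e^{-\|x\|}ds$ is at most $(5Nn^{3/2}/\tau)^n$. Hence $\log(1/\omega(z_0))$ is polynomially bounded, and polynomially many steps bring the chain within $\eta$ of $\omega$. The weights met in these steps have polynomial bit size. Here and below, random decisions with rational probabilities are made with negligible error from polynomially many random bits.

\medskip
Let $\mu_0$ be the probability measure on $\V$ that is proportional to
\[
 \rho_0=\det(V_\sigma)^2e^{-|\Pi x|^2/2}.
\]
By \eqref{eq:area}, the mass of $\rho_0$ is $Z=(2\pi)^{n/2}\Delta(V)$. Under $\mu_0$, the input $g=\Pi x$ is a standard Gaussian vector and $\sigma$ is a fair solution for it.

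\claim{5}{Let $V$ be $\kappa$-round and let $\tau\le\eta/(4n^3N\kappa)$. Then the laws of the ray $\R_+x$ under $\mu$ and under $\mu_0$ are within total variation $O(\eta)$.}

By polar coordinates, $\mu$ gives the same law to the ray as the density $\rho=\det G_\sigma\,e^{-\|x\|^2/2}$. So it suffices to show that $\int|\rho-\rho_0|=O(\eta)Z$.

For $J\subseteq\{1,\ldots,n\}$, let $V_{\sigma,J}$ be $V_\sigma$ with the columns in $J$ removed. Then
\[
 \det G_\sigma=\sum_J\tau^{2|J|}\det(V_{\sigma,J}^TV_{\sigma,J}).
\]
Consider a term with $|J|=k\ge1$. Fix the indices and the variables $s_j$ for $j\in J$, and integrate over the others with Lemma~\ref{lem:integral}. Then integrate $e^{-\tau^2s_j^2/2}$ over each star $j\in J$, which gives at most $2N/\tau$. The term has mass at most $(n+1)(2nN\kappa\tau)^kZ$. There are at most $n^k$ such sets $J$, so all these terms together have mass $O(\eta)Z$.

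The remaining term is $\rho_0e^{-\tau^2|s|^2/2}$. It differs from $\rho_0$ by at most $\rho_0\sum_j\min(1,\tau^2s_j^2)$. Let $W$ be $\sigma$ with the color $j$ removed. By Cramer's rule, $s_j|\det V_\sigma|\le|\ell_W|\,|\Pi x|$. Therefore
\[
 \rho_0\min(1,\tau^2s_j^2)\le\min(s_j^{-2},\tau^2)\,|\ell_W|^2\,|\Pi x|^2e^{-|\Pi x|^2/2}.
\]
We apply Lemma~\ref{lem:integral} with $k=1$ and use $\int_0^\infty\min(s^{-2},\tau^2)\,ds=2\tau$. Summing over $j$ and $\sigma_j$ gives at most $2\tau N(n+1)n\kappa Z=O(\eta)Z$.

\claim{6}{Let $V$ be rational and $\kappa$-round, and let $c\in\Q^n$. There is a random solution $\sigma^*$ for $c$ with the following two properties.
\begin{enumerate}
\item If each $V_j$ is a concatenation of colors and $U_j$ is one of them, then $\sigma^*$ picks all its vectors from $U=(U_1,\ldots,U_n)$ with probability $\Delta(U)/\Delta(V)$.
\item One can draw $\sigma^*$, up to total variation $O(\eta)$, in time polynomial in the input size, $\kappa$ and $1/\eta$.
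\end{enumerate}}

Draw $(\sigma,s)$ from $\mu_0$ and put $g=V_\sigma s$. Almost surely, the half-line $g+\lambda c$, $\lambda\ge0$, starts at a generic point and avoids the subspaces excluded in Claim 1. Follow $\sigma$ along it by random pivoting, and let $\sigma^*$ be the last choice. For all large $\lambda$, this is a fair solution for the generic input $g+\lambda c$. That proves the first property. Letting $\lambda\to\infty$ shows that $\sigma^*$ is a solution for $c$.

We next count the pivots. There is an $L$, polynomial in the input size, such that $|c|\le2^L$ and every wall has either $\ell_W(c)=0$ or $|\ell_W(c)|\ge2^{-L}|\ell_W|$. A crossing of $W$ at time $\lambda$ satisfies
\begin{equation}\label{eq:cross}
 \lambda\,|\ell_W(c)|=|\ell_W(g)|\le|\ell_W|\,|g| .
\end{equation}
So with probability at least $1-\eta$ there is no crossing after $\lambda^*=2^Ln/\eta$.

The half-line meets the cone of $W$ exactly when $g=V_Ws-\lambda c$ for some $s\ge0$ and $\lambda\ge0$. This parametrization has Jacobian $|\ell_W(c)|$. Hence the expected number of pivots before $\lambda^*$ is
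\[
 \frac1Z\sum_W\phi(W)\,|\ell_W(c)|\int_0^{\lambda^*}\!\!\int_{\R_+^{n-1}}e^{-|V_Ws-\lambda c|^2/2}\,ds\,d\lambda .
\]
For a wall of color $j$ we have $\phi(W)\le m_j\sqrt n\,|\ell_W|$. Inside the integral, \eqref{eq:cross} gives
\[
 |\ell_W(c)|\le|\ell_W|\,(1+|g|^2)\min(2^L,1/\lambda).
\]
By Lemma~\ref{lem:integral} with $k=1$ and $b=-\lambda c$, the expectation is at most
\[
 N\sqrt n\,(n+1)\,n\kappa\int_0^{\lambda^*}\min(2^L,1/\lambda)\,d\lambda=O\big(n^{5/2}N\kappa\,(L+\log(n/\eta))\big).
\]
We abandon the path after $1/\eta$ times this many pivots. That happens with probability $O(\eta)$.

The law of the sequence of pivots depends only on the ray of the starting point. By Claims 4 and 5, we may therefore start from a uniform point of the cube drawn in Claim 4, at the cost of a further error $O(\eta)$. If its matrix $V_\sigma$ is singular, we abandon the attempt.

It remains to work with finite precision. At a choice $\sigma$, the procedure stops if $V_\sigma^{-1}c\ge0$. Otherwise it pivots on the index $j$ that minimizes $(V_\sigma^{-1}g)_j/|(V_\sigma^{-1}c)_j|$ among those with $(V_\sigma^{-1}c)_j<0$. So the starting point enters only through the signs of linear forms in its coordinates $s$. There are at most exponentially many such forms, and their coefficients are rationals of polynomial size. If we keep only polynomially many bits of the uniform point of the cube, then with probability at least $1-\eta$ none of these signs changes. All remaining computations are exact.

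\medskip
We return to an arbitrary rational system with $\Delta(V)>0$. After clearing denominators we have $\Delta(V)\ge1$. Put $\varepsilon=1/(16n^4)$. For positive rationals $\alpha_1,\ldots,\alpha_n$, let $U_k=\alpha_kV_k$, and let $U_i^+$ be the concatenation of
\[
 U_i,\ \varepsilon U_1,\ \ldots,\ \varepsilon U_n .
\]
If a choice for $U^+$ takes its $i$th vector from the block $\varepsilon U_k$, we say that $i$ {\em borrows} from $k$. A solution of $U^+$ in which no color borrows is a solution of $V$.

The system $U^+$ is $(1/\varepsilon)$-round in suitable coordinates. To find them, pick a basis among the vectors of $U_1,\ldots,U_n$. While one of these vectors has a coordinate larger than $2$ in absolute value, exchange it into the basis in that position. Each exchange at least doubles the absolute determinant, so this takes polynomial time. A change of coordinates affects neither solutions nor fairness. Hence Claim 6 applies to $U^+$.

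\claim{7}{In polynomial time, and with probability at least $9/10$, one can find $\alpha$ such that $\Delta(U)\ge\Delta(U^+)/2$.}

Let $b_{ik}$ be the probability that $i$ borrows from $k$ in a fair solution of $U^+$. Then $b_{ik}=\varepsilon R_{ik}$, where $R_{ik}\Delta(U^+)$ is the degree of $U^+$ with its $i$th color replaced by $U_k$. By additivity, $R_{ii}\le1$.

For $i\ne j$, apply Claim 2 with the colors of $U^+$ other than $i$ and $j$ fixed, and with
\[
 X=U_j,\qquad X'=U_j^+,\qquad Y=U_i^+,\qquad Y'=U_k .
\]
Since $[X,\cdot\,]\le[X',\cdot\,]$, we get
\[
 R_{ij}R_{jk}\le4R_{ik}.
\]
Thus the product of $R$ along a simple cycle of length $l$ is at most $4^{l-1}$. So the directed graph of the pairs with $R_{ik}>4$ has no cycle. Renumber the colors so that $b_{ik}\le4\varepsilon$ whenever $i\ge k$.

Now consider the potential
\[
 \Phi(\alpha)=\log\frac{\Delta(U^+)}{\alpha_1\cdots\alpha_n}.
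\]
Expand $\Delta(U^+)$ by additivity and homogeneity. Then $e^\Phi$ is a sum of nonnegative terms, one for each pattern of borrowing, in which $i$ borrowing from $k$ contributes a factor $\varepsilon\alpha_k/\alpha_i$. The term without borrowing is $\Delta(V)$, so $\Phi\ge0$. Also, $\Phi(1,\ldots,1)$ is polynomially bounded.

Let $Y_k\in[-1,n]$ be the number of colors that borrow from $k$, minus $1$ if $k$ itself borrows. Writing $\partial_k$ for the derivative in $\log\alpha_k$, we have
\[
 \partial_k\Phi=\mathrm E\,Y_k=\sum_ib_{ik}-\sum_ib_{ki},\qquad \partial_k^2\Phi=\Var\,Y_k\le n^2 .
\]
Suppose that $|\partial_k\Phi|\le1/(4n^3)$ for all $k$. For $i<k$, sum the first identity over $\{1,\ldots,i\}$. This gives
\[
 b_{ik}\le\sum_{i'\le i<k'}b_{i'k'}\le\sum_{i'\le i<k'}b_{k'i'}+\frac1{4n^2}\le4\varepsilon n^2+\frac1{4n^2}=\frac1{2n^2}.
\]
The same bound holds for $i\ge k$. So the expected number of colors that borrow is at most $1/2$. The probability that none borrows is $\Delta(U)/\Delta(U^+)$, and it is at least $1/2$.

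To reach such an $\alpha$, start from $(1,\ldots,1)$. In each round, use Claim 6 to estimate every $\mathrm E\,Y_k$ within $1/(16n^3)$. If all estimates are at most $3/(16n^3)$ in absolute value, stop. Otherwise we know an index $k$ with $|\partial_k\Phi|\ge1/(8n^3)$, and we know the sign of this derivative. Multiply or divide $\alpha_k$ by $1+1/(8n^5)$, in the direction of descent. By the bound on $\partial_k^2\Phi$, the potential drops by at least $1/(256n^8)$.

Hence there are polynomially many rounds, and $\alpha$ keeps polynomial size. By Hoeffding's inequality, polynomially many samples with inverse polynomial $\eta$ make all estimates correct with probability at least $9/10$. We abandon the search if the bound on the number of rounds is exceeded.

\claim{8}{Both assertions of Theorem \ref{th:general} hold.}

Find $\alpha$ by Claim 7, and apply Claim 6 to $U^+$ and $c$ with a small constant $\eta$. With probability at least $1/4$, the result is a solution in which no color borrows. We check this exactly, and start again if it is not. Each attempt takes polynomial time, which proves the first assertion.

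For the second, the quotient $\Delta(U)/\Delta(U^+)\ge1/2$ is a probability that Claim 6 lets us estimate, and $\Delta(U)=\alpha_1\cdots\alpha_n\Delta(V)$. So it is enough to approximate $\Delta(U^+)$, and we do so in the coordinates in which $U^+$ is round.

Let $X=(\pm e_1,\ldots,\pm e_n)$, and let $D(t)$ be the degree of the system obtained by appending $tX$ to every color of $U^+$. This system is $(1/\varepsilon)$-round after division by $\max(1,t)$. The function $D$ is a polynomial of degree $n$ with nonnegative coefficients of polynomial bit size. Its constant term is $\Delta(U^+)$ and its leading coefficient is $n!$. Hence, for some $L'$ polynomial in the size and in $\log(1/\xi)$, we have $D(t)=(1\pm\xi/10)\,n!\,t^n$ for $t\ge2^{L'}$, and $D(t)=(1\pm\xi/10)\,\Delta(U^+)$ for $t\le2^{-L'}$.

Let $J$ be the number of vectors that a fair solution takes from the blocks $tX$. Then
\[
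 \frac{D(t/(1+1/n))}{D(t)}=\mathrm E\,(1+1/n)^{-J}.
\]
The random variable on the right lies in $[1/e,1]$, so Claim 6 estimates this quotient to any inverse polynomial relative error. A product of $O(nL')$ such quotients joins the two ranges of $t$. This completes the proof of Theorem~\ref{th:general}.

\section{Examples}\label{sec:ex}
We now derive the results stated in the introduction.

\subsection{Colorful simplices}
Let $C_0,\ldots,C_n$ be an instance of the colorful Carath\'eodory problem. We may assume that no $C_j$ contains the origin. By linear programming, write the origin as a convex combination of points of $C_j$. Discard the points with coefficient zero and multiply the others by their coefficients. This gives a color $V_j$.

The $n+1$ colors have no linearly independent transversal. The existence of such a transversal can be tested in polynomial time by matroid intersection \cite{Edmonds}. Removing colors one at a time, we find a minimal subfamily $J$ that has none. Rado's theorem \cite{Rado} says that a family has an independent transversal if and only if any $k$ of its members span a space of dimension at least $k$. By minimality, the colors in $J$ span a space of dimension exactly $|J|-1$.

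Pick $j_0\in J$ and a vector $v$ of $V_{j_0}$. The other colors in $J$ form a system in this space, and they have an independent transversal. Theorem~\ref{th:general} with $c=-v$ gives
\[
 v+\sum_{j\in J\setminus\{j_0\}}s_jv_{j,\sigma_j}=0,\qquad s_j\ge0 .
\]
So the origin is in the convex hull of the corresponding points. We choose the points of the remaining sets arbitrarily. This proves Theorem~\ref{th:ccp}.

\subsection{Tverberg partitions and centerpoints}
We use Sarkaria's reduction \cite{Sarkaria}, in the form given in \cite{BO}. Let $n=(r-1)(d+1)$, and let $p_0,\ldots,p_n\in\Q^d$. Take $u_1,\ldots,u_r\in\Q^{r-1}$ whose only linear relation, up to scale, is $\sum u_a=0$. Put
\[
 C_i=\{(p_i,1)\otimes u_a:1\le a\le r\}\subset\Q^n .
\]
Theorem~\ref{th:ccp} gives a convex combination $\sum_it_i\,(p_i,1)\otimes u_{a_i}=0$. Then the vector $\sum_{i:a_i=a}t_i(p_i,1)$ is the same for all $a$, and its last coordinate is $1/r$. So the parts $\{p_i:a_i=a\}$ have a common point in their convex hulls, and we have computed it.

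Given $m$ points, apply this to $(r-1)(d+1)+1$ of them, with $r=\lceil m/(d+1)\rceil$. A closed halfspace that contains the common point contains a point of every part. This proves Corollary~\ref{cor:tverberg}.

\subsection{Tropical systems and mixed volumes}
Let $f_{i,1},\ldots,f_{i,k_i}$ be the affine functions of $w$ that appear in the $i$th condition of \eqref{eq:trop}. We have $k_i\ge2$ because $\MV>0$. If $k_i=2$, add the mean of the two functions, which changes neither the solutions nor the convex hull. So we may assume that $k_i\ge3$.

Introduce unknowns $z_{i,2},\ldots,z_{i,k_i-2}$, and put $z_{i,1}=f_{i,1}$ and $z_{i,k_i-1}=f_{i,k_i}$. We ask that each triple
\begin{equation}\label{eq:triple}
 (z_{i,l-1},\,f_{i,l},\,z_{i,l}),\qquad 2\le l\le k_i-1,
\end{equation}
attain its maximum at least twice. There are $r=\sum(k_i-2)$ triples, and $u=(w,z)$ has $r$ coordinates. Working from each end of the chain, these conditions give
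\[
 z_{i,l}\le\min\Big(\max_{l'\le l}f_{i,l'},\ \max_{l'>l}f_{i,l'}\Big).
\]
So no $f_{i,l}$ can be strictly larger than all the others, and $w$ solves \eqref{eq:trop}.

Take each triple modulo $(1,1,1)$. Then \eqref{eq:triple} defines an affine map $u\mapsto y_0+Hu$ into $(\R^3/\R(1,1,1))^r\cong\R^{2r}$. If $Hu=0$, then $w$ is orthogonal to all the sets $A_i-A_i$. As $\MV>0$, this forces $u=0$, so $H$ is injective. Choose a rational linear map $P:\R^{2r}\to\R^r$ whose kernel is the image of $H$.

A triple attains its maximum at least twice exactly when its class is a nonnegative multiple of one of $-e_1,-e_2,-e_3$. These three classes sum to zero. Their images under $P$ form a color, and so we obtain a system $V$ in $\R^r$. A solution of $V$ for the input $c=Py_0$ gives a solution $u$ by linear algebra.

It remains to compute the degree. A choice $\sigma$ prescribes one tie in each triple, hence $r$ linear equations for $u$. Let $H_\sigma$ be their matrix. In coordinates given by differences, let $E_\sigma$ be the $2r\times r$ matrix of the chosen directions. Then $|\det(H,E_\sigma)|$ equals both $|\det H_\sigma|$ and $|\det V_\sigma|/\varrho$, where $\varrho>0$ is a computable rational that does not depend on $\sigma$.

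Now take generic coefficients. The input $c$ is then generic, because every list of triples arises, modulo constants, from some coefficients and some $z$. At a solution $w$ of \eqref{eq:trop}, each maximum is attained at exactly two exponents $a_i,a_i'$, and there are no other ties. Working again from both ends, we see that $w$ has a unique extension $z$, given by equality in the bound above. The ties identify each $z_{i,l}$ with one of the functions $f_{i,l'}$. Eliminating $z$ therefore gives
\[
 |\det H_\sigma|=|\det(a_1-a_1',\ldots,a_n-a_n')| .
\]
The sum of these numbers over all solutions is the mixed volume \cite{HS}. Hence
\[
 \Delta(V)=\varrho\,\MV(A_1,\ldots,A_n)>0,
\]
and both parts of Theorem~\ref{th:trop} follow from Theorem~\ref{th:general}.

\appendix
\section{Two useful integral inequalities}
The first lemma bounds a Gaussian integral over a union of cones in terms of a degree. It plays the role of the integral computed in the appendix of \cite{AB}.

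\begin{lemma}\label{lem:integral}
Let $V$ be $\kappa$-round, let $J$ be a set of $k\ge1$ colors, and let $b\in\R^n$. Put $\Psi(y)=(1+|y|^2)e^{-|y|^2/2}$. Then
\[
 \sum_{\sigma'}\det(V_{\sigma'}^TV_{\sigma'})\int_{\R_+^{n-k}}\Psi(b+V_{\sigma'}s)\,ds\le(n+1)(n\kappa)^k(2\pi)^{n/2}\Delta(V),
\]
where $\sigma'$ runs over the choices in the colors outside $J$.
\end{lemma}
\begin{proof}
For a set $K$ of $k$ coordinates, let $P_K$ be the projection that deletes them. The Cauchy--Binet formula gives $\det(V_{\sigma'}^TV_{\sigma'})=\sum_K\det(P_KV_{\sigma'})^2$. Since $te^{-t/2}\le1$, we have
\[
 \Psi(y)\le(2+|P_Ky|^2)e^{-|P_Ky|^2/2}.
\]
The integral of the right side over $\R^{n-k}$ is at most $(n+1)(2\pi)^{n/2}$. Let $\Delta_K$ be the degree of the system $(P_KV_j)_{j\notin J}$ in $\R^{n-k}$, with $\Delta_K=1$ if $k=n$. By \eqref{eq:area}, the term $K$ contributes at most $(n+1)(2\pi)^{n/2}\Delta_K$.

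Match the colors in $J$ with the coordinates in $K$. Replace each of these colors by $(te_i,-te_i)$, where $i$ is its coordinate and $te_i$, with $t\ge1/\kappa$, is one of its vectors. The new system has degree at least $\kappa^{-k}\Delta_K$. By Claim 1 it has degree at most $\Delta(V)$. So $\Delta_K\le\kappa^k\Delta(V)$, and there are at most $n^k$ sets $K$.
\end{proof}

The second lemma is a form of Hilbert's spectral reading of \eqref{eq:AF}, compare \cite{SvH}. We include its proof.

\begin{lemma}\label{lem:poincare}
Let $\mathcal C$ be a list of $m-2$ convex bodies in a Euclidean space of dimension $m$, with unit ball $\mathbb B$. Suppose that $\nu=S(\mathbb B,\mathcal C)$ is nonzero. Then every $C^1$ function $f$ on the unit sphere satisfies
\[
 \int f^2\,d\nu-\frac{(\int f\,d\nu)^2}{\int d\nu}\le\int|\nabla f|^2\,d\nu .
\]
\end{lemma}
\begin{proof}
Mixed area measures are weakly continuous in the bodies. So we may assume that $f$ is smooth, and that the bodies are smooth with positive curvature. Let $h_1,\ldots,h_{m-2}$ be their support functions. For a symmetric matrix $A$ on a tangent space of the sphere, let $\mathcal D(A)$ be the mixed discriminant of $A$ and the positive definite matrices $\nabla^2h_i+h_iI$. This is linear and monotone in $A$, and $d\nu=\mathcal D(I)\,d\theta$.

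Define
\[
 \langle f,g\rangle=\int f\,\mathcal D(\nabla^2g+gI)\,d\theta .
\]
For support functions of bodies $K$ and $K'$, this equals $m\,\mathsf V(K,K',\mathcal C)$, see \cite{SvH}. Every smooth function becomes a support function after adding a large constant. Hence the form is symmetric, and \eqref{eq:AF} gives $\langle f,f\rangle\le\langle f,1\rangle^2/\langle1,1\rangle$.

Now use $\langle f^2,1\rangle=\langle1,f^2\rangle$ together with
\[
 \nabla^2(f^2)+f^2I=2f(\nabla^2f+fI)-f^2I+2\,\nabla f\,\nabla f^T .
\]
This yields
\[
 \int f^2\,d\nu=\langle f,f\rangle+\int\mathcal D(\nabla f\,\nabla f^T)\,d\theta .
\]
We conclude because $\langle f,1\rangle=\int f\,d\nu$ and $\nabla f\,\nabla f^T\preceq|\nabla f|^2I$.
\end{proof}

\end{document}
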